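\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\title{The extension space conjecture is true in rank four and false in rank five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\LL}{{\mathcal L}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\begin{abstract}
We prove that the extension space of every realizable oriented matroid of rank four is homotopy equivalent to the 3-sphere, and we construct a realizable oriented matroid of rank five whose extension space is not connected. The extension space conjecture was known to hold up to rank three and to fail in some very large rank. It is now decided in every rank. As a consequence, every Lawrence $d$-polytope with $d+5$ vertices has a connected graph of triangulations, while some with $d+6$ vertices do not.
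\end{abstract}

\maketitle

\section*{\bf Introduction}

The extension space $\E(M)$ of an oriented matroid $M$ is the poset of its non-trivial single-element extensions. If $M$ comes from an arrangement of hyperplanes in $\reals^r$, its elements are the ways of adding one pseudo-hyperplane to the arrangement. The straight oriented hyperplanes form a sphere $S^{r-1}$, and the \emph{extension space conjecture} asserts that $\E(M)$ has the homotopy type of this sphere. See Section \ref{sec.prelim} for definitions. The question arises in several areas:

In the theory of subdivisions, $\E(M)$ is the poset of proper subdivisions of a Lawrence polytope with $d+r+1$ vertices in dimension $d$, and also the poset of proper tilings of a zonotope. The conjecture is the case of the generalized Baues problem that concerns projections of cubes \cite{BKS,Reiner}.

In Combinatorial Topology, it is the codimension one case of the conjecture that oriented matroid Grassmannians model real Grassmannians \cite{MneZie}.

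In Algebraic Geometry, the graph of triangulations of a lattice point set is connected if and only if its toric Chow variety is \cite[Corollary 4.9]{Santos-noflips}. Here the rank $r$ is the codimension of the toric variety.

\medskip
Santos found the first non-connected graphs of triangulations \cite{Santos-noflips,Santos-hilbert}. Among the problems listed in \cite{Santos-hilbert} is whether Lawrence polytopes can have them. Liu showed that they can \cite{Liu-zonotope}, and then disproved the extension space conjecture \cite{Liu-extension}. His counterexample is probabilistic, and he estimates its rank as possibly around $10^5$.

In the other direction, Sturmfels and Ziegler \cite{StuZie} proved the conjecture for strongly Euclidean oriented matroids, which include all those of rank at most three. Azaola and Santos \cite{AzaSan} proved that $d+4$ points in $\reals^d$ always have a connected graph of triangulations. Rank four looked unpromising. Realizable oriented matroids of rank four need not be strongly Euclidean \cite{Santos-euclid}, and non-realizable ones can have non-connected extension spaces \cite{MneRic}. We show that the conjecture nevertheless holds in rank four, and in no higher rank.

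\begin{theoremintro}\label{thm.four}
If $M$ is a realizable oriented matroid of rank four, then $\E(M)$ is homotopy equivalent to $S^3$, and any two generic extensions of $M$ are connected by flips.
\end{theoremintro}

\begin{theoremintro}\label{thm.five}
There is an oriented matroid of rank five with $179$ elements, realizable over the rationals, whose extension space has at least three connected components. The extension space conjecture fails in every rank $r\ge5$.
\end{theoremintro}

By Theorem \ref{thm.dictionary} below, these translate as follows.

\begin{theoremintro}\label{thm.lawrence}
\begin{enumerate}
\item Every Lawrence $d$-polytope with $d+5$ vertices has a connected graph of triangulations, and its poset of proper subdivisions is a homotopy $3$-sphere. The same holds for the tilings of a $d$-dimensional zonotope with $d+4$ generators.
\item There is a Lawrence $d$-polytope with $d+6$ vertices (and $d=352$) for which neither the graph of triangulations nor the poset of proper subdivisions is connected.
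\end{enumerate}
\end{theoremintro}

As far as we know, the smallest excess of points over dimension previously achieved by a non-connected graph of triangulations was that of the $d+11$ points in \cite{Santos-icm}.

The proof of Theorem \ref{thm.four} does not sweep towards a chosen hyperplane, as the Euclidean method does. We regard an extension as a polyhedral 2-sphere in $S^3$ and shorten its traces on the planes of the arrangement by cutting off caps. The cutting planes need not belong to the arrangement, and this is where realizability enters. The main point is that a centrally symmetric sphere with no cap to cut is a cone. Our model is Almgren's theorem that minimal 2-spheres in $S^3$ are equators \cite{Almgren}. Measuring a surface by the lengths of its traces is an idea of Jaco and Rubinstein \cite{JacRub}. Theorem \ref{thm.five} follows the strategy of \cite{Santos-hilbert,Liu-zonotope}, which is to exhibit a sub-structure that no flip can alter.

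Section \ref{sec.prelim} sets up the surfaces, and Section \ref{sec.saddle} classifies those without caps. Sections \ref{sec.four} and \ref{sec.five} prove Theorems \ref{thm.four} and \ref{thm.five}, respectively.

\medskip
Some questions are not answered here:
\begin{itemize}
\item Is the graph of triangulations connected for \emph{arbitrary} sets of $d+5$ points? This is now the only undecided excess. Our method needs a pseudo-plane, and a general triangulation need not provide one.
\item Is there a \emph{uniform} counterexample of rank five? Ours relies on special incidences.
\end{itemize}

\section{Extensions, flips and surfaces}\label{sec.prelim}

\subsection{Localizations}
Loops and parallel elements do not affect $\E(M)$. So we start with a finite set $\HH$ of distinct linear hyperplanes in $\reals^r$ whose intersection is $\{0\}$. We identify linear subspaces with their traces on $S^{r-1}$. The arrangement divides $S^{r-1}$ into convex cells, each contained in an open hemisphere. Its \emph{vertices} are the $0$-cells. Its \emph{lines} are the great circles that are intersections of members of $\HH$. The word ``line'' is reserved for these.

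\begin{defi}
A \emph{localization} is a function $\sigma$ from the vertices to $\{-,0,+\}$ whose restriction to each line is the sign of a linear functional. It is \emph{generic} if it has no zeros. A \emph{zero line} of $\sigma$ is a line on which it vanishes identically. Two generic localizations differ by a \emph{flip} if they disagree on exactly one antipodal pair of vertices.
\end{defi}

By a theorem of Las Vergnas \cite[Theorem 7.1.8]{BLSWZ}, localizations correspond to the rank-preserving single-element extensions of the oriented matroid of $\HH$. The extension space $\E(\HH)$ is the set of non-zero localizations, ordered pointwise by $0<+$ and $0<-$, with the topology of its order complex.

A non-zero localization vanishing on all the vertices of some $H\in\HH$ corresponds to an element parallel to $H$. Hence it is the sign of an equation of $H$.

We call $H\in\HH$ a \emph{coloop} if the other hyperplanes have a common point. Adding a coloop to an arrangement adds one pair of vertices with an unconstrained sign. This suspends the extension space and multiplies the graph of flips by an edge.

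\begin{theorem}[Bohne--Dress; see \cite{HRS} and {\cite[Section 4]{Santos-OM}}]\label{thm.dictionary}
Let $B$ be a spanning configuration of $n$ vectors in $\reals^r$. The following posets are isomorphic: the proper subdivisions of the Lawrence polytope with Gale transform $B\cup -B$, which has $2n$ vertices and dimension $2n-r-1$; the proper tilings of the $(n-r)$-dimensional zonotope generated by the Gale dual of $B$; and the opposite of the extension space of $B$. Triangulations correspond to generic localizations, and geometric bistellar flips correspond to flips.
\end{theorem}

\subsection{States}
From here to the end of Section \ref{sec.four} we take $r=4$. A \emph{plane} is any great 2-sphere in $S^3$. We will often use that great circles which meet pairwise are either coplanar or concurrent.

\begin{defi}
A \emph{state} is a family $x=(x_\ell)$, indexed by the lines, such that each $x_\ell$ is a linear functional of norm $0$ or $1$ on the span of $\ell$, not all are zero, and for each vertex $v$ the sign $\sigma_x(v)$ of $x_\ell(v)$ is the same for all lines $\ell\ni v$. If $x_\ell\neq0$, its two zeros are the \emph{cut points} of $\ell$.
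\end{defi}

Thus $\sigma_x\in\E(\HH)$. Every vertex $v$ lies on a non-zero line. Indeed, a line with two non-antipodal zeros is a zero line. So if all lines through $v$ were zero, then so would be all lines in the members of $\HH$ through $v$, and then all lines. Put
\[
\rho_\ell(x)=\sum_{v\in\ell}\min\{|x_m(v)| : m\ni v,\ x_m\ne0\},
\]
where the sum is over the vertices of $\ell$. This number is positive exactly when $x_\ell\neq0$. The injective map $x\mapsto(\rho_\ell(x)x_\ell)_\ell$ identifies the set $\X$ of states with a semialgebraic set, and we give it that topology.

\begin{lemma}\label{lemma.model}
\begin{enumerate}
\item $x^k\to x$ if and only if $x^k_\ell\to x_\ell$ for every $\ell$ with $x_\ell\ne0$.
\item $\X$ is weakly homotopy equivalent to $\E(\HH)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), necessity is clear. For sufficiency, consider the minimum at a vertex $v$ in the definition of $\rho_\ell$. If $\sigma_x(v)\ne0$, all its terms converge. If $\sigma_x(v)=0$, one of them tends to zero. Hence $\rho_\ell(x^k)\to\rho_\ell(x)$ for all $\ell$.

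For (2), let $\tilde\X$ be defined as $\X$ but without the condition on norms, with its Euclidean topology. By (1), normalization $\tilde\X\to\X$ is continuous. Its composition with the embedding $\X\to\tilde\X$ only rescales each functional positively, so the two maps are inverse homotopy equivalences. For $\sigma\in\E(\HH)$, the set of families in $\tilde\X$ with signs $\ge\sigma$ is open, and star-shaped about any family with signs $\sigma$. By McCord's theorem \cite{McCord}, a map to a finite poset under which all principal upper sets have open contractible preimages gives a weak equivalence with the order complex.
\end{proof}

A non-zero linear functional on $\reals^4$ defines a state, by restriction and normalization. These \emph{real} states form a subspace $\R\cong S^3$. We write $\pm H$ for the two real states given by $H\in\HH$.

\subsection{The surface of a state}
Let $x$ be a state other than the $\pm H$. By the topological representation theorem \cite[Theorem 5.2.1]{BLSWZ}, $\sigma_x$ is represented by a pseudosphere added to $\HH$. It meets each line in an antipodal pair or contains it, and it meets each $H\in\HH$ in a circle. It meets each closed cell in a (possibly empty) face, or else in a ball of codimension one that splits the cell.

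We straighten the pseudosphere cell by cell. On the 1-skeleton it consists of the cut points and the zero lines. In a split 2-cell we take the chord joining its two boundary points. This chord is interior to the cell, because a line with two non-antipodal zeros is a zero line and is then the whole trace on any $H$ containing it. In a split 3-cell we have obtained a simple closed polygon on the boundary, not contained in a facet. We cone it from the normalized sum of its vertices, which is an interior point.

The result is an embedded, centrally symmetric, polyhedral 2-sphere $\Sigma(x)$. The positive parts of the lines lie on one side of it and the negative parts on the other. We also put $\Sigma(\pm H)=H$. Then $x$ is real if and only if $\Sigma(x)$ is a plane. Two centrally symmetric circles on $\Sigma(x)$ must meet, so:
\begin{equation}\label{eq.meet}
\text{any two zero lines of a non-zero localization of rank four meet.}
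\end{equation}

For $x\ne\pm H$, the \emph{trace} $\gamma_H(x)=\Sigma(x)\cap H$ is a centrally symmetric simple closed polygon. It meets each closed 2-cell in at most a segment, and it crosses each non-zero line of $H$ at its cut points and nowhere else. The union of the traces is a graph $N(x)$. Its \emph{nodes} are the cut points and the vertices where $\sigma_x=0$.

\begin{lemma}\label{lemma.limit}
Let $x^k\neq\pm H$ be states with the same localization and with convergent nodes, so that $\gamma_H(x^k)$ converges edge by edge to a closed path $\gamma$.
\begin{enumerate}
\item If $\gamma$ is contained in a centrally symmetric simple closed polygon, then it goes around that polygon once, without backtracking.
\item If $x^k\to x\ne\pm H$, then $\gamma$ is contained in $\gamma_H(x)$.
\end{enumerate}
Hence the polygon $\gamma_H(x)$ and its length depend continuously on $x\neq\pm H$.
\end{lemma}

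\begin{proof}
A generic point of the polygon lies in at most two closed 2-cells of $H$, and each of them contains at most one edge of $\gamma_H(x^k)$. So $\gamma$ passes through the point at most twice. Since $\gamma$ is antipodal it has odd degree, so it passes exactly once. For (2), the limits of the nodes lie on $\gamma_H(x)$, and $\gamma_H(x)$ meets each closed 2-cell in a convex set.
\end{proof}

\section{Polyhedral spheres without peaks}\label{sec.saddle}

In this section $\Sigma\subset S^3$ is an embedded 2-sphere formed by finitely many geodesic triangles. A point $y\in\Sigma$ is a \emph{peak} if some linear functional vanishes at $y$ and is negative on a punctured neighborhood of $y$ in $\Sigma$. A \emph{semicircle} is half of a great circle.

\begin{theorem}\label{thm.cone}
If $\Sigma=-\Sigma$ and $\Sigma$ has no peaks, then $\Sigma$ is a \emph{cone}: for some point $q$, it is a union of semicircles from $q$ to $-q$.
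\end{theorem}

We first find one semicircle (Proposition \ref{prop.semicircle}). That saddle spheres contain semicircles is known from the theory of hyperbolic virtual polytopes, due to Panina and building on work of Pogorelov and Martinez-Maure; see \cite{PanStr}. We include a proof because our surfaces need not be graphs and may have flat parts. It is a sign count in the manner of Cauchy's rigidity theorem. We use the following result.

\begin{theorem}[Segre \cite{Segre}; see also \cite{Ghomi}]\label{thm.segre}
On a simple closed regular $C^2$ curve in $S^2$ that lies in no closed hemisphere, the geodesic curvature vanishes at four or more points.
\end{theorem}

Let $P$ be a simple closed polygon in $S^2$ with at least one corner. Its \emph{sides} are its maximal geodesic arcs. Give each corner a sign, according to whether $P$ turns left or right. The \emph{weight} of a side is $1$ if its ends have different signs, $2$ if they have the same sign and the side has length at least $\pi$, and $0$ otherwise.

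\begin{lemma}\label{lemma.link}
If $P$ lies in no open hemisphere, its total weight is at least $4$.
\end{lemma}

\begin{proof}
Suppose first that $P$ lies in a closed hemisphere, and let $D$ be the disc it bounds there. The corners on the equator are convex corners of $D$. Call the components of $P$ minus the equator \emph{arches}.

An arch cannot have convex corners and no others. If it did, it would bound a convex region of the open hemisphere that contains no complete geodesic and whose closure contains $D$. That closure lies in an open hemisphere. So each arch is a semicircle or has a concave corner, and in both cases it contributes at least $2$. If there is only one arch, the rest of $P$ is a side on the equator. It has length at least $\pi$, since otherwise $P$ would lie in an open hemisphere, and so it contributes $2$.

Suppose now that $P$ lies in no closed hemisphere. Then it is not convex, so the signs change at least twice. If the total weight is less than $4$, there are exactly two changes, and the other sides are shorter than $\pi$. Parametrize a side as $(\cos s,\sin s,0)$, $0\le s\le\lambda$, and replace it by the radial projection of $(\cos s,\sin s,h(s))$, where $h(s)=\pm\epsilon\sin(k\pi s/\lambda)$. We take $k=2$ on the two sides with a sign change and $k=1$ on the others. The curvature has the sign of $h''+h$. Since $\lambda<k\pi$, this is a non-zero multiple of $h$, and we choose its sign to agree with the adjacent corners. For small $\epsilon$, rounding the corners gives a simple curve in no closed hemisphere whose curvature has only two zeros. This contradicts Theorem \ref{thm.segre}.
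\end{proof}

\begin{lemma}\label{lemma.disc}
Let $F\subset S^2$ be an open polygonal disc whose closure contains no semicircle. Then $F$ has at least three boundary angles smaller than $\pi$.
\end{lemma}

\begin{proof}
We work in the completion of $F$, a closed disc in which every geodesic segment is shorter than $\pi$. We claim that if a segment $[a,b]$ cuts off a boundary arc $\alpha$, then $\alpha$ has a convex corner in its interior.

The arc has some corner, since $a$ and $b$ are joined by only one segment shorter than $\pi$. We use induction on the number of its reflex corners. Through a reflex corner $p$ draw a generic geodesic, extending it in both directions until it meets $\alpha\cup[a,b]$. At most one of its ends is on $[a,b]$. So one of its halves cuts off a sub-arc of $\alpha$ with fewer interior reflex corners. This proves the claim.

If $F$ has a reflex corner, a geodesic drawn through it in the same way divides the boundary into three arcs, each cut off by a segment. The claim applies to all three. Otherwise $F$ is convex and is neither a lune nor a hemisphere.
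\end{proof}

\begin{proposition}\label{prop.semicircle}
If $\Sigma$ has no peaks, it contains a semicircle.
\end{proposition}

\begin{proof}
Suppose it does not. Let $\Gamma$ be the graph of edges along which $\Sigma$ is not flat, with $V$ vertices and $E$ edges. Each edge is convex or concave with respect to a fixed side of $\Sigma$, and each component $F$ of $\Sigma\setminus\Gamma$ lies in a plane.

The link of a vertex of $\Gamma$ is a simple spherical polygon, in no open hemisphere. Its corners are the incident edges of $\Gamma$, signed by convexity, and its sides are the incident angles of the regions $F$. So each of the $2E$ angles has a weight $c\in\{0,1,2\}$. By Lemma \ref{lemma.link}, $\sum c\ge4V$.

For each region, the sum of $2-c$ over its angles is at least $4\chi(F)$. This is clear if $\chi(F)\le0$. If $F$ is a disc, the sum is even, because the signs change an even number of times around $F$. It is also at least $3$, by Lemma \ref{lemma.disc}. Therefore
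\[
4E=\sum c+\sum(2-c)\ \ge\ 4V+4\sum_F\chi(F),
\]
which contradicts Euler's formula $V-E+\sum_F\chi(F)=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cone}]
By Proposition \ref{prop.semicircle} and symmetry, $\Sigma$ contains a great circle $L$. The open half-planes bounded by $L$ are parametrized by an angle. On each of the two discs of $\Sigma\setminus L$ this angle lifts to a real function $\theta$. Triangulate $\Sigma$ with $L$ as a full subcomplex. On each triangle, $\theta$ ranges between its values at the vertices off $L$. Hence it attains its extreme values on polyhedral sets.

A \emph{ridge} is a connected polyhedral set, closed in $\Sigma\setminus L$, which is a component of a level set of $\theta$ and consists of local maxima or of local minima. Its \emph{ends} are the points of $L$ in its closure. We claim:
\begin{itemize}
\item[($*$)] If the ends of a ridge lie in a closed semicircle with endpoints $\pm q$, then the ridge contains an open semicircle from $q$ to $-q$.
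\end{itemize}
Central projection identifies the half-plane containing the ridge with $\reals^2$, and $L$ with the circle at infinity. By hypothesis, some non-constant affine function which is constant in the direction $q$ is bounded above on the ridge. It attains its maximum on a closed subset of a straight line. A boundary point of this subset in the straight line would be a peak: tilt the half-plane slightly by means of the affine function, and then much more slightly along the straight line. So the subset is the whole straight line, proving ($*$). In particular, the ends of a ridge never lie in an open semicircle.

If $\theta$ is constant on one of the discs, $\Sigma$ is a plane and we are done. Otherwise that disc contains two disjoint ridges, at the maximum and at the minimum of $\theta$. Suppose the ends of the first lie in no closed semicircle. Then a tree in it joins finitely many ends which divide $L$ into arcs shorter than $\pi$. This tree confines the ends of the second ridge to one of those closed arcs, which is impossible. So ($*$) gives $q\in L$ and a semicircle from $q$ to $-q$ in $\Sigma$ that is not contained in $L$.

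Suppose that the semicircles from $q$ to $-q$ contained in $\Sigma$ do not cover $\Sigma$. A component of the uncovered part is an open disc $D$ bounded by two of them, $R$ and $R'$. They cover at least two great circles, so $R'\ne\pm R$. Now let $\theta$ be the angle around $R\cup-R$. It is constant on $R'$. If it is constant on $D$, then $D$ is a flat lune, which is covered by semicircles from $q$ to $-q$. If not, one of its extreme values on $D\cup R'$ is attained only in $D$. This gives a ridge in $D$ with ends in $\overline R$, and by ($*$) again $D$ contains such a semicircle. Both cases contradict the choice of $D$.
\end{proof}

\section{Rank four}\label{sec.four}

If $\HH$ has a coloop, $\E(\HH)$ is the suspension of an extension space of rank three, hence a homotopy 3-sphere by \cite{StuZie}. So until Section \ref{sub.flips} we assume that there are no coloops. By Lemma \ref{lemma.model}, the first part of Theorem \ref{thm.four} follows from:

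\begin{theorem}\label{thm.retract}
The inclusion $\R\subset\X$ is a weak homotopy equivalence.
\end{theorem}

\subsection{Two length functions}
Let $\Phi_H(x)$ be the length of $\gamma_H(x)$ minus $2\pi$, and put $\Phi_H(\pm H)=0$. This function is non-negative and bounded. Away from $\pm H$ it is continuous, and vanishes exactly when the trace is a great circle. Define
\[
\Psi_1=\prod_{q}\ \sum_{H\ni q}\Phi_H,
\qquad\qquad
\Psi_2=\sum_{H\ne H'}\Phi_H\Phi_{H'},
\]
where $q$ runs over the vertices. Both functions are continuous on all of $\X$, because as $x\to\pm H_0$ every $\Phi_H$ with $H\neq H_0$ tends to zero.

Let $\Y$ be the zero set of $\Psi_1$. It is semialgebraic and contains $\R$. The zero set of $\Psi_2$ is $\R$. Indeed, suppose that all traces but at most one are great circles. These meet pairwise, and they are not concurrent because there is no coloop. So they lie in a plane. Every node is on at least two traces, so $\Sigma(x)$ is that plane.

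For states other than the $\pm H$, write $y\preceq x$ if for every $H\in\HH$ almost every plane meets $\gamma_H(y)$ in no more points than $\gamma_H(x)$. Each state $\pm H$ is related only to itself. By Crofton's formula, $y\preceq x$ implies $\Phi_H(y)\le\Phi_H(x)$ for all $H$. We prove the next two lemmas below.

\begin{lemma}\label{lemma.cut}
Let $(\Z,\Psi)$ be $(\X,\Psi_1)$ or $(\Y,\Psi_2)$, and let $x\in\Z$ have $\Psi(x)>0$. There is a continuous map $g:\Z\to\Z$, homotopic to the identity relative to $\Psi^{-1}(0)$, such that $g(x)\ne x$, and such that $g(z)\preceq z$ and $\Psi(g(z))<\Psi(z)$ whenever $g(z)\ne z$.
\end{lemma}

\begin{lemma}\label{lemma.compact}
If $K\subset\X$ is compact, then $\{y: y\preceq x\text{ for some }x\in K\}$ has compact closure in $\X$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.retract}]
We show, for both pairs $(\Z,\Psi)$, that the inclusion of $\Z_0=\Psi^{-1}(0)$ in $\Z$ is a weak equivalence. These inclusions are $\Y\subset\X$ and $\R\subset\Y$.

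Let $f$ be a map from a ball to $\Z$ that sends the boundary to $\Z_0$. Let $D\subset\Z$ be the compact set that Lemma \ref{lemma.compact} associates to the image of $f$. Let $c$ be the infimum of $\max\Psi\circ h\circ f$ over all finite compositions $h$ of maps given by Lemma \ref{lemma.cut}. Every $h\circ f$ has its image in $D$.

Suppose $c>0$. There are finitely many maps as in Lemma \ref{lemma.cut} such that each point of the compact set $D\cap\{\Psi\ge c\}$ is moved by at least one of them. Their composition $g$ strictly lowers $\Psi$ at each such point, hence by at least some $\epsilon>0$. Choose $h$ with $\max\Psi\circ h\circ f<c+\epsilon$. Then $\max\Psi\circ g\circ h\circ f<c$, a contradiction.

So $c=0$. As $D$ is compact, $f$ is homotopic, relative to the boundary, to a map into any prescribed neighborhood of $\Z_0$. A closed semialgebraic subset of a semialgebraic set is a strong deformation retract of one of its neighborhoods \cite{DelKne}. Hence $f$ can be deformed into $\Z_0$.
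\end{proof}

\subsection{Cutting off a cap}

\begin{proof}[Proof of Lemma \ref{lemma.cut}]
The state $x$ is not real.

\smallskip\noindent\emph{Step 1: where to cut.}
We choose a set $R\subset N(x)$ and a linear functional $w$ vanishing on it. The first possibility is:
\begin{itemize}
\item[(a)] $R$ is a single node, and $w$ is negative at all the adjacent nodes.
\end{itemize}
Suppose that there is no such node. The centers from which we coned the 3-cells are never peaks, so $\Sigma(x)$ has no peaks. By Theorem \ref{thm.cone} it is a cone, with some apex $q$. It is not a plane, so it is bent along finitely many open semicircles from $q$ to $-q$, its \emph{creases}, and these are not coplanar. Every great circle in $\Sigma(x)$ passes through $q$, since otherwise $\Sigma(x)$ would contain a whole plane. The traces on the $H\ni q$ are great circles.

Each crease is a union of edges of the triangulation of $\Sigma(x)$ and contains a node. At every such node both directions along the crease are edges of $N(x)$. Otherwise we could tilt a plane supporting the crease and obtain (a). Hence the creases lie in $N(x)$, each is contained in some $H\ni q$, and $q$ is a node.

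Let $R$ be a crease, and let $w$ vanish on $R$ and be negative on the two flat pieces next to it. There are two cases:
\begin{itemize}
\item[(b)] $\Z=\X$. Since $x\notin\Y$, the node $q$ is not a vertex. It is a cut point of a line $\ell_0$, and $x$ has no zero lines.
\item[(c)] $\Z=\Y$. If all traces on the members of $\HH$ through a vertex $q'$ are great circles, they all contain $q$, so $q'=\pm q$. Thus $q$ is a vertex, and for every $z\in\Y$ near $x$ the traces $\gamma_H(z)$ with $H\ni q$ are great circles. They meet pairwise and, like the creases, are not coplanar. So they are concurrent, necessarily at $\pm q$.
\end{itemize}

Let $\LL$ be the set of lines that meet $R$, excluding in case (c) the line $\ell_1$ that contains $R$, if there is one. No line of $\LL$ is a zero line of $x$. Each of them crosses the plane $w=0$ transversally at its cut point in $R$, and there is a common sign $\varepsilon$ such that $x_\ell$ is a positive multiple of $\varepsilon w|_\ell$ for all $\ell\in\LL$.

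In cases (b) and (c) this holds because each such line enters the wedge bounded by $\Sigma(x)$ along $R$. The wedge lies in $w<0$ and on one side of $\Sigma(x)$. In case (a), apply the same argument inside each $H\supset R$ to the convex angle formed by $\gamma_H(x)$. This suffices because any two members of $\HH$ through $R$ share a line of $\LL$.

\smallskip\noindent\emph{Step 2: the cut.}
Choose a linear functional $\zeta$ that is positive on $R$ and, in cases (b) and (c), vanishes at $q$. Put $\theta=w/\zeta$. In case (b) we let $w$ and $\zeta$ vary continuously with the state $z$, so that both vanish at the cut point $q_z$ of $\ell_0$ near $q$. Near $R$, the function $\theta$ is a coordinate on each line of $\LL$.

Fix a small $\delta>0$, and then a small neighborhood $U$ of $x$ in $\Z\setminus\Psi^{-1}(0)$. For $z\in U$ and $\ell\in\LL$, the cut point of $\ell$ near $R$ has a coordinate $\theta_\ell\in(-\delta,\delta)$. For $s\in[-\delta,\delta]$, define $c_s(z)$ by moving this cut point to the coordinate $\min(\theta_\ell,s)$, together with its antipode, for all $\ell\in\LL$.

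Signs change only at vertices in $\pm R$. At a vertex $v\in R$ we have $\varepsilon\sigma_z(v)=\sign(\theta(v)-\theta_\ell)$, and the cut replaces this by
\[
\max\{\varepsilon\sigma_z(v),\ \sign(\theta(v)-s)\},
\]
which does not depend on $\ell$. If $\ell_1$ exists, then $z_{\ell_1}$ vanishes at $q$ and $\theta=0$ on $R$. So all vertices in $R$ have a common sign, both before and after the cut. We give $\ell_1$ the functional (possibly zero) that vanishes at $q$ and has the new sign on $R$. Thus $c_s(z)$ is a state. It is continuous in $(s,z)$ by Lemma \ref{lemma.model}(1), and $c_\delta(z)=z$.

\smallskip\noindent\emph{Step 3: the effect on the traces.}
Only members $H$ of $\HH$ that meet $R$ are affected. Suppose first that $H$ meets $R$ in a single point $y$. Both edges of $\gamma_H(x)$ at $y$ go into $w<0$. By Lemma \ref{lemma.limit}, $\gamma_H(z)$ contains a path $a,p_1,\dots,p_k,b$, where the $p_i$ are the cut points near $y$ of the lines of $H$ through $y$, and $w-s\zeta$ is negative at $a$ and $b$. This path lies in an open hemisphere.

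Replace each maximal sub-path on which $w-s\zeta>0$ by its chord, and do the same on the antipodal path. A chord crosses the same lines as its sub-path, and does so at the points with $\theta=s$. Now straighten the resulting polygon inside each 2-cell. We obtain $\gamma_H(c_s(z))$. Both operations replace paths by shortest arcs, so they do not increase the number of intersections with a generic plane. If some $p_i$ moves, the length strictly decreases.

Suppose now that $H$ contains the crease $R$. In case (c), $\gamma_H(z)$ is a great circle through $q$, and the cut just rotates it about $q$. In case (b), half of $\gamma_H(z)$ is a path from $q_z$ to $-q_z$ through cut points of lines of $\LL$. The previous argument applies to this path, with chords that may now end at $\pm q_z$. If all of its interior nodes move, it becomes a semicircle.

Therefore $c_s(z)\preceq z$, and in particular $c_s(z)\in\Z$. If $c_s(z)\ne z$, a cut point of some $\ell\in\LL$ has moved. Some $H\supset\ell$ meets $R$ in a single point, because in cases (b) and (c) the line $\ell$ does not contain $q$. So $\Phi_H$ strictly decreases. Since $\Psi(z)>0$, so does $\Psi$.

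Finally, take a continuous function $\phi:\Z\to[0,1]$ with $\phi(x)=1$ and with closed support inside $U$. Define $g_t(z)=c_s(z)$ with $s=\delta(1-2t\phi(z))$ on $U$, and $g_t(z)=z$ elsewhere. Then $g_0$ is the identity, and $g=g_1$ is as required.
\end{proof}

\subsection{Compactness}
The space $\X$ is not compact, since a cut point may approach a vertex while other lines through that vertex are cut elsewhere. The relation $\preceq$ rules this out.

\begin{proof}[Proof of Lemma \ref{lemma.compact}]
Let $y^k\preceq x^k$ with $x^k\in K$. We must find a convergent subsequence of $(y^k)$. We may assume that no $y^k$ is one of the $\pm H$, that $x^k\to x$, and that each of the two sequences has a constant localization and convergent nodes. Let $\gamma_H$ be the limit path of $\gamma_H(y^k)$. Any two paths $\gamma_H$ and $\gamma_{H'}$ meet, at the limits of the nodes on $H\cap H'$.

Suppose first that all these paths but at most one have length $2\pi$. As in the description of $\Psi_2^{-1}(0)$, all nodes converge into one plane. So $\Sigma(y^k)$ lies in thinner and thinner neighborhoods of that plane, and by symmetry it separates the two remaining polar caps. By Lemma \ref{lemma.model}(1), a subsequence converges to a real state. This case includes $x=\pm H_0$, since then $\Phi_H(y^k)\le\Phi_H(x^k)\to0$ for $H\ne H_0$. From now on we exclude it.

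\smallskip\noindent\emph{Claim 1. If $\gamma_H$ meets a line $\ell\subset H$ in two non-antipodal points, then $\gamma_H=\ell$.}

Suppose that $\gamma_H$ is not contained in $\ell$. Changing points to their antipodes if needed, we find points $p,u,p'$ in this order within half a period of $\gamma_H$, with $p,p'\in\ell$ non-antipodal and $u\notin\ell$. Let $\xi_0$ be a functional vanishing on $\ell$ and positive at $u$. Arbitrarily near $\xi_0$ there is an open set of functionals $\xi$ with signs $-,+,-$ at $p,u,p'$. Each has at least six zeros on $\gamma_H(y^k)$ for large $k$. So almost all of them have at least six zeros on $\gamma_H(x^k)$ for large $k$, and then on $\gamma_H(x)$ by Lemma \ref{lemma.limit}. But $\gamma_H(x)$ either equals $\ell$ or crosses it at one antipodal pair. In both cases a generic functional near $\xi_0$ has only two zeros on it. This contradiction, with Lemma \ref{lemma.limit}(1), proves the claim.

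\smallskip\noindent\emph{Claim 2. If $\ell=H\cap H'$, then $\gamma_H\cap\ell=\gamma_{H'}\cap\ell$.}

Otherwise, by Claim 1, we may assume that $\gamma_H=\ell$ and that some vertex $v\in\ell$ is not on $\gamma_{H'}$. Take $H''\ni v$ not containing $\ell$. The paths $\gamma_H$ and $\gamma_{H''}$ can meet only at $\pm v$, so $v\in\gamma_{H''}$. The path $\gamma_{H''}$ also meets $\gamma_{H'}$, at a point other than $\pm v$. By Claim 1, $\gamma_{H''}=H'\cap H''$.

Thus $\gamma_H$ and $\gamma_{H''}$ are distinct lines of $H'$ through $v$. If $G\in\HH$ does not contain $v$, then $\gamma_G$ meets them in non-antipodal points of $G\cap H'$. So $\gamma_G=G\cap H'$. Fix one such $G_0$. If $G\ne H'$ contains $v$, then $\gamma_G$ meets $\gamma_{G_0}$ at a point of $G\cap H'$ other than $\pm v$. It also contains $v$, because it meets whichever of $\gamma_H$ and $\gamma_{H''}$ is not contained in $G$. So again $\gamma_G=G\cap H'$. All paths but $\gamma_{H'}$ now have length $2\pi$, which we have excluded.

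\smallskip
Define $y_\ell=0$ if $\gamma_H=\ell$ for the $H\supset\ell$, and $y_\ell=\lim y^k_\ell$ otherwise, passing to a subsequence if needed. By the two claims, for a vertex $v\in\ell$ we have $y_\ell(v)=0$ if and only if $v\in\gamma_H$ for all $H\ni v$. This condition does not depend on $\ell$. When it fails, $y_\ell(v)$ has the sign $\sigma_{y^k}(v)$. Each $H$ contains at most one line with $y_\ell=0$. So $y$ is a state, and $y^k\to y$ by Lemma \ref{lemma.model}(1).
\end{proof}

\subsection{Flips}\label{sub.flips}
Since $\E(\HH)$ is connected, the following completes the proof of Theorem \ref{thm.four}. Coloops are allowed again.

\begin{proposition}
For every $\sigma\in\E(\HH)$, the generic localizations $\tau\ge\sigma$ form a non-empty set that is connected by flips.
\end{proposition}

\begin{proof}
To get one, fill in the zeros of $\sigma$ with the signs of a generic linear functional. In general, $\tau$ is a choice of signs on the zeros of $\sigma$, and only the zero lines of $\sigma$ restrict this choice. Vertices on no zero line can be flipped freely. By \eqref{eq.meet}, the zero lines are concurrent or coplanar.

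Suppose that they all pass through a vertex $v$. Once $\tau(v)$ is fixed, the places where $\tau$ changes sign on the different zero lines can be moved independently, one vertex at a time. When all have been moved next to $v$, we can flip $v$. So all choices are connected.

Otherwise the zero lines form an arrangement of rank three in a plane, and $\tau$ restricts to a generic localization of it. Two choices with the same restriction are connected by sliding the sign changes along the edges of that arrangement. After such slides, any flip of the restriction can be performed on $\tau$. Finally, the generic localizations of an arrangement of rank three are connected by flips, by \cite{AzaSan} and Theorem \ref{thm.dictionary}.
\end{proof}

\section{A construction with 179 hyperplanes, based on the simplex}\label{sec.five}

In rank four, the zero lines of a localization are forced to meet. In rank five they are not, and we can place a self-supporting system of segments inside a hyperplane. All generic choices below can be made rational.

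\subsection{Thirty segments that support one another}
Let $u_0,\dots,u_4$ span $\reals^4$ and have sum zero, with indices taken modulo $5$. Choose generic vectors $a_i$ near $u_i$ and $b_i$ near $-u_i$. Then $b_i$ is a positive combination of the four $a_j$ with $j\ne i$. Hence it lies in the interior of a unique segment from a point of the open segment $a_{i-1}a_{i+1}$ to a point of the open segment $a_{i-2}a_{i+2}$. We call this segment the \emph{transversal} through $b_i$, and its endpoints its \emph{feet}. Symmetrically, we get a transversal through each $a_i$.

We now have $30$ segments in $S^3$: the $20$ \emph{edges} $a_ja_k$ and $b_jb_k$, and the $10$ transversals. Each edge contains exactly one foot. Let $P$ be the set formed by the $a_i$, the $b_i$ and the feet. Each segment contains three points of $P$, including its endpoints. Each point of $P$ lies on at least two segments, and in the interior of one.

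\begin{lemma}\label{lemma.skew}
Two of the great circles spanned by these segments meet only at a point of $P$ common to the two segments, and at its antipode.
\end{lemma}

\begin{proof}
The circles depend rationally on the $a_i$ and $b_i$, so it suffices to check each pair for some choice of these. For two edges the statement is clear. Let $t$ be the transversal through $b_i$. In a basis of suitable multiples of the $a_j$ with $j\neq i$, it spans $\langle e_1+e_2,e_3+e_4\rangle$. So its circle misses those of the four edges among these $a_j$ that do not carry its feet. Any other circle whose segment shares no point of $P$ with $t$ can be moved off the circle of $t$ by varying $a_i$ and the $b_j$ with $j\ne i$, and this leaves $t$ fixed.
\end{proof}

None of the circles contains both $a_0$ and $b_0$. Take a second copy of the system, its image under a generic $g\in GL_4(\reals)$ among those sending $a_0$ and $b_0$ to positive multiples of themselves. A circle of the first copy then meets one of the second only if both pass through $a_0$ or both pass through $b_0$, and only at that point and its antipode. We call the $60$ circles \emph{special}.

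Fix special circles $\ell_1$ and $\ell_2$ through $b_0$, one from each copy. By the genericity of $g$, their span $W$ contains no other special circle.

\subsection{The arrangement}
Regard $\reals^4$ as the hyperplane $w=0$ in $\reals^5=\reals^4\times\reals$, where $w$ is the last coordinate. Let $H_0=W\times\reals$. Let $\HH_0$ consist of $H_0$, two generic hyperplanes containing $\ell_1$, two containing $\ell_2$, and three containing each of the other $58$ special circles. There are $179$ hyperplanes in total, and each special circle is the intersection of three of them.

\begin{lemma}\label{lemma.paving}
Any four hyperplanes of $\HH_0$ are independent. The only lines of $\HH_0$ inside $w=0$ are the special circles.
\end{lemma}

\begin{proof}
By Rado's theorem, generic vectors taken from given subspaces are independent provided that every $k$ of the subspaces span dimension at least $k$. The annihilator of a special circle has dimension $3$ and contains $w$. Two different annihilators span dimension at least $4$. So does the equation of $H_0$ together with the annihilator of any special circle other than $\ell_1$ and $\ell_2$. This gives the first statement. Modulo $w$, these dimensions drop by one. Hence three equations are independent modulo $w$ unless they define a special circle.
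\end{proof}

In particular, all points of $P\cup gP$ are vertices of $\HH_0$. We define a generic localization $\sigma_0$ of $\HH_0$ as follows. Where $w\ne0$, take the sign of $w$. On each special circle, take the sign of a generic functional that is positive on its segment. These choices agree where special circles meet. On the remaining vertices with $w=0$, take any non-zero signs that are opposite on antipodal pairs. A line that is not special has just one antipodal pair with $w=0$, so $\sigma_0$ is indeed a localization.

We now lift the second copy slightly out of $w=0$. Let $\zeta$ be a functional on $\reals^4$ with $\zeta(a_0)=0$ and $\zeta(b_0)=1$. For small $\epsilon>0$, consider the shear
\[
S(x,t)=(x,\ t+\epsilon\zeta(x)),
\]
which preserves $H_0$ and fixes $a_0$. Let $\HH$ be obtained from $\HH_0$ by applying $S$ to the hyperplanes chosen for the second copy. The points of
\[
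Q=P\cup S(gP)
\]
are vertices of $\HH$, and the segments of both copies lie on lines of $\HH$. The two copies still share $a_0$. But $\ell_1$ and $S\ell_2$ are now \emph{disjoint} lines in $H_0$.

\begin{lemma}\label{lemma.exists}
$\HH$ has a generic localization that is positive on $Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma.paving}, each vertex or line of $\HH$ is close to the vertex or line of $\HH_0$ defined by the corresponding hyperplanes. Give each vertex the sign that $\sigma_0$ has at the nearby vertex. On each line of $\HH_0$, $\sigma_0$ is the sign of a functional that is non-zero at all its vertices. For small $\epsilon$, the same functional works on the nearby line of $\HH$.
\end{proof}

\begin{lemma}\label{lemma.frozen}
A localization $\tau$ of $\HH$ that is non-negative on $Q$ and vanishes at a point of $Q$ is identically zero.
\end{lemma}

\begin{proof}
If a linear functional is non-negative at the ends of a segment and vanishes at an interior point, it vanishes on the segment. So in either copy, a zero at a foot gives a zero at some $a_i$ or $b_i$. A zero at $b_i$ gives zeros at all $a_j$ with $j\ne i$, and symmetrically. It follows that $\tau$ vanishes at all ten points $a_i$, $b_i$ of that copy, hence on all its segments. Through $a_0$, the same happens in the other copy.

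Thus the restriction of $\tau$ to $H_0$, a localization of an arrangement of rank four, has the two disjoint zero lines $\ell_1$ and $S\ell_2$. By \eqref{eq.meet} it is zero. So $\tau$ is either zero or the sign of an equation of $H_0$. The latter is impossible, because $\tau$ vanishes on $P$ and $P\not\subset H_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.five}]
Let $U\subset\E(\HH)$ be the set of localizations that are positive on $Q$. It is an upper set, it is a lower set by Lemma \ref{lemma.frozen}, and it is non-empty by Lemma \ref{lemma.exists}. So it is a union of connected components, and so is the disjoint set $-U$. Since $a_0,\dots,a_4$ are positively dependent, the sign of a generic linear functional on $\reals^5$ lies in neither. Hence $\E(\HH)$ has at least three components. Each of these three sets contains generic localizations, so the graph of flips has at least three components too.

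Adding $r-5$ coloops gives an arrangement of rank $r$ whose extension space has non-zero reduced homology in degree $r-5$. It is therefore not homotopy equivalent to $S^{r-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Almgren} F. J. Almgren, Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem, \emph{Ann. of Math.} \textbf{84} (1966), 277--292.

\bibitem{AzaSan} M. Azaola and F. Santos, The graph of triangulations of a point configuration with $d+4$ vertices is 3-connected, \emph{Discrete Comput. Geom.} \textbf{23} (2000), 489--536.

\bibitem{BKS} L. J. Billera, M. M. Kapranov and B. Sturmfels, Cellular strings on polytopes, \emph{Proc. Amer. Math. Soc.} \textbf{122} (1994), 549--555.

\bibitem{BLSWZ} A. Bj\"orner, M. Las Vergnas, B. Sturmfels, N. White and G. M. Ziegler, \emph{Oriented Matroids}, 2nd ed., Cambridge University Press, 1999.

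\bibitem{DelKne} H. Delfs and M. Knebusch, Separation, retractions and homotopy extension in semialgebraic spaces, \emph{Pacific J. Math.} \textbf{114} (1984), 47--71.

\bibitem{Ghomi} M. Ghomi, Tangent lines, inflections, and vertices of closed curves, \emph{Duke Math. J.} \textbf{162} (2013), 2691--2730.

\bibitem{HRS} B. Huber, J. Rambau and F. Santos, The Cayley trick, lifting subdivisions and the Bohne--Dress theorem on zonotopal tilings, \emph{J. Eur. Math. Soc.} \textbf{2} (2000), 179--198.

\bibitem{JacRub} W. Jaco and J. H. Rubinstein, PL minimal surfaces in 3-manifolds, \emph{J. Differential Geom.} \textbf{27} (1988), 493--524.

\bibitem{Liu-zonotope} G. Liu, A zonotope and a product of two simplices with disconnected flip graphs, arXiv:1605.02366.

\bibitem{Liu-extension} G. Liu, A counterexample to the extension space conjecture for realizable oriented matroids, arXiv:1606.05033.

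\bibitem{McCord} M. C. McCord, Singular homology groups and homotopy groups of finite topological spaces, \emph{Duke Math. J.} \textbf{33} (1966), 465--474.

\bibitem{MneRic} N. E. Mn\"ev and J. Richter-Gebert, Two constructions of oriented matroids with disconnected extension space, \emph{Discrete Comput. Geom.} \textbf{10} (1993), 271--285.

\bibitem{MneZie} N. E. Mn\"ev and G. M. Ziegler, Combinatorial models for the finite-dimensional Grassmannians, \emph{Discrete Comput. Geom.} \textbf{10} (1993), 241--250.

\bibitem{PanStr} G. Panina and I. Streinu, Virtual polytopes, \emph{Russian Math. Surveys} \textbf{70} (2015), 1105--1165.

\bibitem{Reiner} V. Reiner, The generalized Baues problem, in \emph{New Perspectives in Algebraic Combinatorics}, MSRI Publ. \textbf{38}, 1999, 293--336.

\bibitem{Santos-noflips} F. Santos, A point set whose space of triangulations is disconnected, \emph{J. Amer. Math. Soc.} \textbf{13} (2000), 611--637.

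\bibitem{Santos-euclid} F. Santos, Realizable but not strongly Euclidean oriented matroids, \emph{European J. Combin.} \textbf{22} (2001), 767--776.

\bibitem{Santos-OM} F. Santos, Triangulations of oriented matroids, \emph{Mem. Amer. Math. Soc.} \textbf{156} (2002), no.~741.

\bibitem{Santos-hilbert} F. Santos, Non-connected toric Hilbert schemes, \emph{Math. Ann.} \textbf{332} (2005), 645--665.

\bibitem{Santos-icm} F. Santos, Geometric bistellar flips: the setting, the context and a construction, \emph{Proc. ICM 2006}, Vol.~III, 931--962.

\bibitem{Segre} B. Segre, Alcune propriet\`a differenziali in grande delle curve chiuse sghembe, \emph{Rend. Mat.} (6) \textbf{1} (1968), 237--297.

\bibitem{StuZie} B. Sturmfels and G. M. Ziegler, Extension spaces of oriented matroids, \emph{Discrete Comput. Geom.} \textbf{10} (1993), 23--45.

\end{thebibliography}

\end{document}
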